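\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem*{MainLemma}{The Main Lemma}
\newtheorem*{HittingLemma}{The Hitting Lemma}
\newtheorem*{CRConjecture}{Cranston and Rabern's Conjecture}
\newtheorem*{ReedConjectures}{Reed's Conjectures}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{CorollaryC}{Corollary C}

\theoremstyle{definition}
\newtheorem*{Notation}{Notation}
\newtheorem*{States}{States}
\newtheorem*{Tree}{The Tree}
\newtheorem*{Attachment}{Attachment}

\theoremstyle{remark}
\newtheorem*{observation}{Observation}

\title{On coloring graphs a quarter of the way from $\Delta+1$ to $\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\chi \leq \frac34(\Delta+1) + \frac14\omega$ for every graph with $\Delta \geq 3$. In particular, $\chi \geq \Delta$ forces $\omega \geq \Delta - 3$, which settles a conjecture of Cranston and Rabern. Using an independent set that hits all maximum cliques, we also prove Reed's conjectured bound $\chi \leq \frac23(\Delta+1) + \frac13\omega$ for all graphs with $\Delta \geq 3$ and $\omega > \frac23(\Delta+1)$. Our results show that Reed's $\omega$, $\Delta$, $\chi$ conjecture holds whenever $\chi \geq \Delta$ and $\Delta \notin \{5,6,8,10\}$. None of them requires $\Delta$ to be large.
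\end{abstract}

\section{Introduction}
\begin{Notation}
Graphs are finite and simple. When only one graph is under discussion, $\chi$, $\omega$ and $\Delta$ denote its chromatic number, clique number and maximum degree. We identify a set of vertices with the subgraph it induces.
\end{Notation}

Our results rest on the following lemma about coloring with an even number of colors.

\begin{MainLemma}
Let $f \geq 2$ and $b \geq 1$ be integers and let $G$ be a graph with $\Delta \leq 2f+3b$ and $\omega \leq 2f$. If $\omega \leq 2f+1-b$ or $f > 3b$, then $\chi \leq 2f+2b$.
\end{MainLemma}

Cranston and Rabern \cite{BigCliques} showed that $\chi \geq \Delta$ implies $\omega \geq \Delta-3$ when $\Delta \geq 13$ or $\Delta \equiv 1 \pmod 3$. They conjectured that no restriction is needed, which left the cases $\Delta \in \{6,8,9,11,12\}$ open.

\begin{CRConjecture}
If $\chi \geq \Delta$, then $\omega \geq \Delta - 3$.
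\end{CRConjecture}

We prove this as one case of a bound for all graphs. For $\chi = \Delta+1$ the bound is Brooks' theorem \cite{Brooks}, and for $\chi = \Delta$ it is the conjecture (which is trivial when $\Delta \leq 2$).

\begin{TheoremA}
If $\Delta \geq 3$, then $\chi \leq \frac34(\Delta+1) + \frac14\omega$.
\end{TheoremA}

Bounds of this form go back to two conjectures of Reed \cite{Reed}.

\begin{ReedConjectures}
\textup{(1)} For all graphs, $\chi \leq \left\lceil \frac12(\Delta+1) + \frac12\omega \right\rceil$.
\textup{(2)} If $\Delta \geq 3$, then $\chi \leq \frac23(\Delta+1) + \frac13\omega$.
\end{ReedConjectures}

Reed proved that $\chi \leq \lceil (1-\varepsilon)(\Delta+1) + \varepsilon\omega \rceil$ for all graphs and some very small $\varepsilon > 0$. Hurley, de Joannis de Verclos and Kang \cite{HJK} obtained $\varepsilon = 0.119$ for sufficiently large $\Delta$. For $\chi = \Delta - 1$, MacDonald \cite{MacDonald} proved $\omega \geq \Delta - 17$ when $\Delta \geq 66$. Theorem A gives $\varepsilon = \frac14$ for every $\Delta$, and $\omega \geq \Delta - 7$ in MacDonald's problem.

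To reach the constant $\frac13$ we use the idea of Rabern \cite{Rabern}, who found an independent set meeting all maximum cliques by applying Haxell's theorem on independent transversals \cite{Haxell}. We quote the sharp form, which is due to King \cite{King}.

\begin{HittingLemma}
If $G$ has $\omega > \frac23(\Delta+1)$, then some independent set of $G$ meets every maximum clique.
\end{HittingLemma}

\begin{observation}
Extend such a set to a maximal independent set and use it as a color class. This lowers both $\Delta$ and $\omega$, so it turns an odd number of colors into an even number at no cost. The Main Lemma then gives Reed's second conjecture throughout the range of The Hitting Lemma.
\end{observation}

\begin{TheoremB}
If $\Delta \geq 3$ and $\omega > \frac23(\Delta+1)$, then $\chi \leq \frac23(\Delta+1) + \frac13\omega$.
\end{TheoremB}

\begin{CorollaryC}
If $\chi \geq \Delta$ and $\Delta \notin \{5,6,8,10\}$, then $\omega \geq \Delta-2$, and Reed's first conjecture holds for the graph.
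\end{CorollaryC}

The interest of Corollary C lies in small degrees. Borodin and Kostochka conjectured that $\chi \geq \Delta \geq 9$ forces $\omega \geq \Delta$, and Chen \cite{Chen} proved this for $\Delta \geq 750$. We do not prove their conjecture, nor either of Reed's conjectures in full.

The proof of The Main Lemma resembles the transversal argument behind The Hitting Lemma: we grow a maximal tree of exchanges and count the exchanges that return to it. We exchange vertices between pairs of color classes, as in the work of Mozhan \cite{Mozhan} (see also \cite{BigCliques}). Moving an earlier vertex back to improve a partition is a device of Catlin and Kostochka, for which see \cite{Destroying}. What we add is a weight that rounds the number of edges in each component up to an even number. It forces the vertices that return to the same place to form a clique.

\section{Proof of The Main Lemma}
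We need seven lemmas. The first five are used again in Section 3, so we give them in a slightly more general setting.

Fix positive integers $f$, $b$ and numbers $r_1, \ldots, r_{f+b} \in \{1,2\}$, and put $k = \sum_i r_i$. Suppose that $G$ has maximum degree at most $k+b$ and is not $k$-colorable. Pass to a minimal induced subgraph that is not $k$-colorable, and add pendant edges until each of its vertices has degree $k+b$. This does not increase the clique number. So we may assume that every degree in $G$ is $1$ or $k+b$, and that $G-v$ is $k$-colorable for some $v$.

\begin{States}
A \emph{state} consists of a vertex $v$, called the \emph{hole}, and a partition of $V(G-v)$ into \emph{parts} $P_1, \ldots, P_{f+b}$ with $\chi(P_i) \leq r_i$. A component of a part is \emph{odd} if it has an odd number of edges. A component with $e$ edges has \emph{weight} $\lceil e/2 \rceil$, and the weight of a state is the total weight of the components of its parts. A state is \emph{optimal} if it has minimum weight and, subject to that, the fewest edges inside parts. A vertex of a part is \emph{loose} if its component is a path with an odd number of edges.
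\end{States}

In any state $P_i + v$ is not $r_i$-colorable. So the hole $v$ has at least $r_i$ neighbors in $P_i$, and if $r_i = 2$ then two of them lie in the same component. In particular $v$ has degree $k+b$. The \emph{excess} of $P_i$ is $|N(v) \cap P_i| - r_i$, and $P_i$ is \emph{free} if its excess is zero. The excesses sum to $b$, so at least $f$ parts are free.

\begin{lem}\label{Weight}
Suppose a vertex is added to a part in which it has $d$ neighbors, and these meet exactly $m$ odd components. Then the weight rises by $\lceil (d-m)/2 \rceil$. Hence deleting a loose vertex lowers the weight by $1$, and deleting a vertex on a cycle lowers it by at least $1$.
\end{lem}
\begin{proof}
If the components met have $e$ edges in total, their weight is $(e+m)/2$, and the new component has weight $\lceil (e+d)/2 \rceil$. For the last sentence, put the deleted vertex back. A loose vertex has $d-m=1$, and a vertex on a cycle has $d-m \geq 1$.
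\end{proof}

The next lemma is Mozhan's argument, adapted to our weight. To \emph{exchange} the hole $v$ with $u \in P_i$ is to put $v$ in $P_i$ and make $u$ the hole.

\begin{lem}\label{Cycle}
Let $P_i$ be free in an optimal state with hole $v$, and let $C$ be the component of $P_i+v$ containing $v$. Then $C$ is an edge if $r_i = 1$ and an odd cycle if $r_i = 2$. Exchanging $v$ with any other vertex of $C$ gives an optimal state.
\end{lem}
\begin{proof}
This is clear if $r_i = 1$. If $r_i = 2$, then $P_i+v$ has an odd cycle, and all its odd cycles contain $v$. Walk along one of them from $v$, and suppose we meet a vertex of degree at least $3$ in $P_i+v$. Let $u$ be the first. Every cycle through $v$ passes through $u$, so exchanging $v$ with $u$ gives a state. By Lemma \ref{Weight} its weight is no larger, and it has fewer edges inside parts, a contradiction. So the cycle is all of $C$. The last assertion holds because the paths $C-u$ are all isomorphic.
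\end{proof}

\begin{lem}\label{Loose}
In an optimal state, let $v$ be the hole or a loose vertex, and let $P_i$ be a part with $r_i = 2$ and $v \notin P_i$. Then it is impossible that the neighbors of $v$ in $P_i$ lie in pairwise different odd components.
\end{lem}
\begin{proof}
Otherwise adding $v$ to $P_i$ creates no cycle and adds no weight. If $v$ is the hole, this $k$-colors $G$. If $v$ is loose, moving it to $P_i$ gives a state of smaller weight.
\end{proof}

\begin{Tree}
We build a subgraph $T$ of $G$ and an optimal state $\sigma_v$ with hole $v$ for each $v \in V(T)$. When $P_i$ is free in $\sigma_v$, write $C(v,i)$ for the edge or cycle given by Lemma \ref{Cycle}. Start with any optimal state, and let $T$ consist of its hole. Process the vertices of $T$ in the order in which they were added. To process $v$, take each free part $P_i$ of $\sigma_v$ for which $v$ is the only vertex of $C(v,i)$ already in $T$. Add $C(v,i)$ to $T$ and call it a \emph{block} of \emph{type} $i$ with \emph{top} $v$. For each new vertex $u$ of this block, obtain $\sigma_u$ from $\sigma_v$ by exchanging $v$ with $u$.

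From now on $T$ is the final graph. It is connected, and the blocks just defined are its blocks in the usual sense. For a block $B$ and $v \in V(T)$, let $g(B,v)$ be the vertex of $B$ nearest to $v$ in $T$. The \emph{branch} of $B$ at $q$ is the set of all $v$ with $g(B,v) = q$. Every block other than $B$ lies in a single branch of $B$.
\end{Tree}

\begin{lem}\label{Position}
Let $v \in V(T)$. For each block $B$ of type $i$, the set $B - g(B,v)$ is a component of $P_i$ in $\sigma_v$, and these sets partition $V(T-v)$. The part containing a vertex outside $T$ does not depend on $v$.
\end{lem}
\begin{proof}
If $u$ and $u'$ lie in a common block $B$, then $B-u$ is a component in $\sigma_u$. We get $\sigma_{u'}$ by replacing this component with $B-u'$, and no other component changes. For general $v$, we pass from $\sigma_{g(B,v)}$ to $\sigma_v$ by such steps in blocks other than $B$. The partition is a property of any tree of blocks.
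\end{proof}

\begin{Attachment}
Suppose $P_i$ is free in $\sigma_v$ but $C(v,i)$ is not a block. Then $C(v,i)-v$ meets $T$. By Lemma \ref{Position} it equals $B-q$ for a block $B$ of type $i$, where $q = g(B,v) \neq v$. We say that $v$ is \emph{attached to $B$ at $q$}. In this case no block containing $v$ has type $i$, and the neighbors of $v$ in the part $P_i$ of $\sigma_v$ are exactly the neighbors of $q$ in $B$. Let $a(B)$ be the number of vertices attached to $B$.
\end{Attachment}

Each free part of $\sigma_v$ corresponds either to a block containing $v$ or to a block to which $v$ is attached. Since $|T| = 1 + \sum_B (|B|-1)$, summing over $v$ gives
\begin{equation}\label{Count}
\sum_B \bigl(|B| + a(B)\bigr) \geq f + f\sum_B (|B|-1).
\end{equation}

\begin{lem}\label{Singles}
Let $v$ be attached to a cycle $B$ of type $i$, and let $u \in V(T)$. In $\sigma_u$, the neighbors of $v$ in $P_i \setminus B$ lie in pairwise different odd components, none of which meets $B$.
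\end{lem}
\begin{proof}
Such a neighbor $z$ is not in $P_i$ in $\sigma_v$. By Lemma \ref{Position}, it lies in the component $B' - g(B',u)$ for some block $B' \neq B$ of type $i$, and $z = g(B',v)$. So $B'$ determines $z$. The component is odd because $B'$ is an odd cycle.
\end{proof}

For the rest of this section, let all $r_i$ equal $2$. Then $k = 2f+2b$, all blocks are odd cycles, and every vertex of $T-u$ is loose in $\sigma_u$.

\begin{lem}\label{Clique}
Let $B$ be a block. For $q \in B$, let $V_q$ consist of $q$ and the vertices attached to $B$ at $q$. If $qw$ is an edge of $B$, then $V_q \cup V_w$ is a clique.
\end{lem}
\begin{proof}
Let $B$ have type $i$ and let $v$ be attached at $q$. By symmetry, it suffices to show that $v$ is adjacent to every other vertex $u$ of $V_q \cup V_w$. We treat $u = q$ first, so for the other choices of $u$ we may assume that $v$ is adjacent to $q$.

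Suppose that $v$ is not adjacent to $u$. The cycle $C(u,i)$ is $B$ with $q$ or $w$ replaced by $u$, and in each case $v$ has exactly two neighbors on it. In $\sigma_u$, exchange $u$ with one of these two. The new state is optimal and $v$ is loose in it. By Lemma \ref{Singles}, the neighbors of $v$ in $P_i$ now lie in different odd components. This contradicts Lemma \ref{Loose}.
\end{proof}

Now let $B$ be a block of type $i$ and length at least $5$. The states $\sigma_w$ with $w \in B$ agree outside $B$, so we may speak of the part containing a vertex attached to $B$. Let $a_q$ be the number of vertices attached to $B$ at $q$, and let $a_{q,j}$ be the number of these in $P_j$. By Lemma \ref{Clique}, we have $a_{q,j} \leq 2$.

\begin{lem}\label{Long}
Let $q \in B$ have neighbors $w$ and $w'$ in $B$.
\begin{enumerate}
\item[(a)] A vertex attached at $q$ and a vertex attached at $w$ lie in different parts.
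\item[(b)] Suppose $v \in P_j$ is attached at $q$ and $P_j$ is free in $\sigma_w$. Then $w$ is attached to a block that contains $v$ but not $q$. Moreover, $q$ is the top of $B$, and $P_j$ has excess at least $a_{q,j}$ in $\sigma_{w'}$.
\item[(c)] $a_q \leq 2b$.
\end{enumerate}
\end{lem}
\begin{proof}
The two vertices in (a) are adjacent by Lemma \ref{Clique}. They lie in different branches of $B$, hence in different components, hence in different parts.

For (b), let $B'-p$ be the component of $P_j$ containing $v$, where $B'$ is a block and $p = g(B',q)$. Since $w$ is adjacent to $v$, we have $C(w,j) = (B'-p)+w$. As $B'$ lies in the branch at $q$, it does not contain $w$. So $w$ is attached to $B'$ at $p$.

Suppose $p = q$. Then $P_i \setminus B$ is the same in $\sigma_v$ and $\sigma_w$. Exchanging $w$ with $v$ in $\sigma_w$ therefore gives an optimal state in which the hole $v$ has exactly the neighbors $q$ and $w'$ in $P_i$. These are adjacent and lie on the path $B-w$, which has at least four vertices. This contradicts Lemma \ref{Cycle}. So $p \neq q$, that is, $q \notin B'$.

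Suppose $q$ is not the top of $B$. Then $p$ is the top of $B'$, and $p$ was added to $T$ after all of $B$. So $w$ was processed before $p$, at a time when $B'-p$ was disjoint from $T$. But then $C(w,j)$ would have become a block. Hence $q$ is the top of $B$.

If $P_j$ were also free in $\sigma_{w'}$, then $w$ and $w'$ would both be attached to $B'$ at $p$, and so adjacent by Lemma \ref{Clique}. They are not, since $B$ is an induced cycle. It remains to exclude the case that $a_{q,j} = 2$ and $P_j$ has excess $1$ in $\sigma_{w'}$. Let $v'$ be the second vertex of $P_j$ attached at $q$. Then $C(w,j)$ is the triangle $wvv'$, so $\{v,v'\}$ is a component of $P_j$, and $w'$ has just one other neighbor in $P_j$. Starting from $\sigma_w$, put $w$ and $w'$ in $P_j$ and move $v$ to $P_i$. This creates no cycle in $P_j$, and by Lemma \ref{Singles} it creates none in $P_i$. So $G$ is $k$-colorable, a contradiction. This proves (b).

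By (b) and $a_{q,j} \leq 2$, the number $a_{q,j}$ is at most the sum of the excesses of $P_j$ in $\sigma_w$ and $\sigma_{w'}$. Summing over $j$ gives (c).
\end{proof}

\begin{proof}[Proof of The Main Lemma]
Suppose the lemma fails, and build $T$ as above. For each block $B$, put
\[s(B) = (f-1)(|B|-1) - 1 - a(B).\]
By (\ref{Count}), we have $\sum_B s(B) \leq -f$. We reach a contradiction by showing that this sum is nonnegative.

If $B$ is a triangle, then Lemma \ref{Clique} shows that $B$ and the vertices attached to it form a clique. Hence $s(B) \geq 2f - \omega \geq 0$. If $B$ has length $\ell \geq 5$, the same lemma gives
\begin{equation}\label{Adjacent}
a_q + a_w \leq \omega - 2 \quad \text{for every edge } qw \text{ of } B.
\end{equation}

\medskip\noindent\emph{Case 1: $f > 3b$.}
For a block of length $\ell \geq 5$, Lemma \ref{Long}(c) gives $a(B) \leq 2b\ell < 3b(\ell-1) \leq (f-1)(\ell-1)$. So $s(B) \geq 0$ for all blocks.

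\medskip\noindent\emph{Case 2: $b \geq 2$ and $\omega \leq 2f+1-b$.}
Let $c(B)$ be the number of blocks whose top is a vertex of $B$ other than the top of $B$. No block is counted twice, so $\sum_B (1-c(B)) \geq 0$. It thus suffices to show that $s(B) \geq 1-c(B)$. A triangle has $s(B) \geq b-1 \geq 1$.

Let $B$ have length $\ell \geq 5$ and let $q \in B$. Applying (\ref{Adjacent}) to a perfect matching of $B-q$ gives $a(B) \leq a_q + \frac{\ell-1}{2}(2f-1-b)$, and so
\[s(B) \geq \tfrac{\ell-1}{2}(b-1) - 1 - a_q \geq 2b-3-a_q.\]
If some $a_q$ is zero, then $s(B) \geq 1$. Otherwise every branch of $B$ contains a block, so $c(B) \geq 4$, while $s(B) \geq -3$ by Lemma \ref{Long}(c).

\medskip\noindent\emph{Case 3: $b = 1$.}
Let $B$ have length $\ell \geq 5$. We show that $s(B) \geq 0$. Name the vertices of $B$ in order by the integers modulo $\ell$, with $0$ the top. For each $q \in B$, exactly one part $\beta(q)$ is not free in $\sigma_q$, and it contains three neighbors of $q$. Call $q$ \emph{regular} if every vertex attached at $q$ lies in both $\beta(q-1)$ and $\beta(q+1)$. By Lemma \ref{Long}, every $q \neq 0$ is regular and $a_q \leq 2$ for all $q$. We also have the following.
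\begin{quote}
$(*)$ If $q-1$ and $q+1$ are regular, then all vertices attached at them lie in one part, and $a_{q-1}+a_{q+1} \leq 3$.
\end{quote}

Suppose $f \geq 3$. If $a_1, \ldots, a_{\ell-1}$ were all positive, then applying $(*)$ along $2,4,\ldots,\ell-1,1,3,\ldots,\ell-2$ would put all the corresponding vertices in one part, contrary to Lemma \ref{Long}(a). So one of these numbers is zero. Together with $a_1+a_3 \leq 3$ and $a_2+a_4 \leq 3$, this gives $a(B) \leq 2\ell-3$, and so $s(B) \geq 0$.

Now let $f = 2$. There are three parts, each state has exactly two free parts, and $a_q+a_{q+1} \leq 2$ by (\ref{Adjacent}). We must show that $a(B) \leq \ell-2$.

Assume first that $0$ is not regular. By symmetry, some $v \in P_j$ is attached at $0$, where $P_j$ is free in $\sigma_1$. By Lemma \ref{Long}(b), the vertex $1$ is attached to a block $B'$ with $v \in B'$ and $0 \notin B'$. So $1$ lies in no block other than $B$, and $a_1 = 0$. The vertex $0$ lies in two blocks, so it is not attached to $B'$. As it is adjacent to $v$, we get $\beta(0) = P_j$. Since $-1$ is regular, Lemma \ref{Long}(a) now gives $a_{-1} = 0$. By Lemma \ref{Long}(b), we have $\beta(-1) = P_j$ and $a_{0,j} = 1$. A vertex attached at $0$ in another part $P_{j'}$ would lie in a part free in $\sigma_{-1}$, and the same argument would give $\beta(0) = P_{j'}$. So $a_0 = 1$. Pairing consecutive vertices among $2, \ldots, \ell-2$ gives $a(B) \leq 1+(\ell-3)$, as required.

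Finally, assume that all vertices of $B$ are regular and $a(B) \geq \ell-1$. If $a_q \leq 1$ for all $q$, then at most one $a_q$ is zero. Since $\ell$ is odd, $(*)$ puts all the attached vertices in one part, contrary to Lemma \ref{Long}(a). So, after a rotation of the names, $a_0 = 2$. Then $a_{\pm 1} = 0$, and $a_{\pm 2} \leq 1$ by $(*)$. The terms of the sum $\sum_q (2-a_q-a_{q+1}) \leq 2$ are nonnegative, and those with $q = 1$ and $q = -2$ are positive. Hence these two equal $1$, the others vanish, and $a_2 = \cdots = a_{\ell-2} = 1$. By $(*)$, the vertices attached at $\ell-2, 0, 2, 4, \ldots, \ell-3$ lie in one part. This again contradicts Lemma \ref{Long}(a).
\end{proof}

\section{Proof of Theorem A}
The Main Lemma misses one case of Theorem A. We handle it with the same tree, letting one part be independent.

\begin{lem}\label{Six}
If $\Delta \leq 6$ and $\omega \leq 2$, then $\chi \leq 5$.
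\end{lem}
\begin{proof}
Suppose not, and build $T$ with $f = 2$, $b = 1$ and $(r_1,r_2,r_3) = (1,2,2)$. Each state has exactly two free parts. The blocks of type $1$ are disjoint edges, and the other blocks are cycles of length at least $5$. Call $w \in V(T)$ \emph{heavy} if $P_1$ is not free in $\sigma_w$. A heavy vertex $w$ has exactly two neighbors in the part $P_1$ of $\sigma_w$.

\medskip\noindent\emph{Claim 1. If $v$ is attached to a cycle $B$ at $q$, and $w$ is a neighbor of $q$ in $B$, then $v \in P_1$ in $\sigma_w$ and $w$ is heavy.}

Let $B$ have type $i$. As there are no triangles, $v$ is not adjacent to $q$, so it has just one neighbor on $B-w$. By Lemma \ref{Singles}, its neighbors in the part $P_i$ of $\sigma_w$ lie in different odd components. By Lemma \ref{Loose}, $v$ is not loose in $\sigma_w$, so $v \in P_1$. If $P_1$ were free in $\sigma_w$, then exchanging $w$ with $v$ would give an optimal state violating Lemma \ref{Loose}. This proves Claim 1.

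\medskip
In particular, a vertex attached to a cycle lies in an edge block. So a heavy vertex is attached to nothing, and lies in two cycle blocks. For an edge block $yy'$, let $U_y$ be the set of vertices attached to it at $y'$. These are adjacent to $y$, are not heavy, and lie in no edge block.

\medskip\noindent\emph{Claim 2. We have $|U_y| \leq 2$. If $|U_y| = 2$, then $y$ has a heavy neighbor $w$ in the non-free part of $\sigma_y$ such that $y \in P_1$ in $\sigma_w$.}

Let $u \in U_y$. In $\sigma_y$ it lies in a component $B'-p$, where $B'$ is a cycle block. Since $B'$ lies in the branch at $y'$, we have $y \notin B'$. If the part containing $u$ were free in $\sigma_y$, then $y$ would be attached to $B'$ at $p$, and $u$ would be heavy by Claim 1. So $U_y$ lies in the non-free part of $\sigma_y$. This part contains three neighbors of $y$, two of them in the same component.

Suppose $w \neq u$ is a neighbor of $y$ in $B'-p$. The states $\sigma_u$ and $\sigma_w$ have the same part $P_1$, and it contains $y$. If $w$ is not heavy, then $y$ is the only neighbor in $P_1$ of each of $u$ and $w$. These two vertices are nonadjacent, and $w$ is loose in $\sigma_u$. So moving both into $P_1$ and making $y$ the hole lowers the weight of $\sigma_u$, which is impossible. Thus $w$ is heavy, and in particular $w \notin U_y$. Hence the vertices of $U_y$ lie in different components, and there are at most two of them. If there are two, then the third neighbor of $y$ shares a component with one of them and is the required $w$. This proves Claim 2.

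\medskip
Let there be $c$ cycle blocks, $m$ edge blocks, $h$ heavy vertices, $t$ vertices attached to a cycle, and $d$ vertices $y$ with $|U_y| = 2$. No vertex is attached to two cycles. There are $2h$ pairs $(w,y)$ in which $w$ is heavy and $y$ is a neighbor of $w$ in the part $P_1$ of $\sigma_w$. Claim 1 supplies $2t$ such pairs with $w$ in a free part of $\sigma_y$, and Claim 2 supplies $d$ with $w$ in the non-free part. So $2t+d \leq 2h$, and
\[\sum_B a(B) \leq t + 2m + d \leq 2m+2h-t.\]

Every vertex lies in at most two blocks. Those in two are the heavy vertices and the $2m-t$ ends of edge blocks that are not attached to a cycle. Hence $c+m-1 = h+2m-t$. If both ends of an edge block were attached to cycles, that edge would be all of $T$, which is absurd. So $t \leq m$, and therefore $t \leq h \leq h+m-t = c-1$. We conclude that
\[\sum_B a(B) \leq 2(c-1)+t \leq 3(c-1).\]
But (\ref{Count}) gives $\sum_B a(B) \geq 2 + \sum_B (|B|-2) \geq 2+3c$.
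\end{proof}

\begin{proof}[Proof of Theorem A]
Let $G$ be a counterexample and put $b = \Delta+1-\chi \geq 0$. The failure of the bound means that $\omega \leq \Delta-4b$. We obtain a contradiction by coloring $G$ with $\Delta-b$ colors. If $b = 0$, Brooks' theorem does this.

Let $b \geq 1$ and put $f = \lfloor (\Delta-3b)/2 \rfloor$. Then $2 \leq \omega \leq 2f+1-b$, so $f \geq 1$. If $f = 1$, then $b = 1$, $\omega = 2$ and $\Delta = 6$, and Lemma \ref{Six} applies. So let $f \geq 2$. If $\Delta = 2f+3b$, The Main Lemma gives $\chi \leq 2f+2b = \Delta-b$. If $\Delta = 2f+3b+1$, let $I$ be a maximal independent set. Then $\Delta(G-I) \leq 2f+3b$, and The Main Lemma applied to $G-I$ gives $\chi(G) \leq 1+2f+2b = \Delta-b$.
\end{proof}

\section{Proof of Theorem B}
Here an arbitrary maximal independent set would lose too much, and we take one that hits the maximum cliques.

\begin{proof}[Proof of Theorem B]
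Let $G$ be a counterexample and put $b = \Delta+1-\chi$. This time $\omega \leq \Delta-3b$. Again we color $G$ with $\Delta-b$ colors, and by Brooks' theorem we may assume that $b \geq 1$. Put $f = \lfloor (\Delta-3b)/2 \rfloor$. The hypothesis on $\omega$ gives
\[2f+1 \geq \omega > 2(\Delta+1-\omega) \geq 6b+2,\]
so $f > 3b$. If $\Delta = 2f+3b$, then $\omega \leq 2f$, and The Main Lemma gives $\chi \leq \Delta-b$. If $\Delta = 2f+3b+1$, use The Hitting Lemma to find a maximal independent set $I$ meeting every maximum clique. Then $\Delta(G-I) \leq 2f+3b$ and $\omega(G-I) \leq 2f$. By The Main Lemma, $\chi(G) \leq 1+2f+2b = \Delta-b$.
\end{proof}

\begin{proof}[Proof of Corollary C]
For $\Delta \leq 4$ the bound $\omega \geq \Delta-2$ is trivial. For odd $\Delta \geq 7$ it is The Main Lemma with $b = 1$ and $f = (\Delta-3)/2$. For $\Delta \geq 12$, Theorem A gives $\omega \geq \Delta-3 > \frac23(\Delta+1)$, and then Theorem B gives $\omega \geq 3\chi-2\Delta-2 \geq \Delta-2$. When $\chi = \Delta$, this is the inequality in Reed's first conjecture. When $\chi = \Delta+1$, that conjecture follows from Brooks' theorem.
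\end{proof}

\end{document}
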